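\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{note}[theorem]{Note}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbf R}
\newcommand{\Sph}{\mathbf S}
\newcommand{\B}{\mathbf B}
\newcommand{\1}{\mathbf 1}
\newcommand{\p}{\mathbf p}
\newcommand{\eps}{\varepsilon}
\newcommand{\hS}{\widehat\Sigma}

\title[Entropy of submanifolds]{A sharp entropy inequality for submanifolds of Cartan--Hadamard manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the entropy of a measure on a submanifold of a Cartan--Hadamard manifold from below, with the optimal constant, by the cost of lowering the Dirichlet energy of the immersion. The bound has no curvature or boundary term and holds in every codimension. It implies the sharp logarithmic Sobolev inequality. It also implies that minimal submanifolds of Cartan--Hadamard manifolds satisfy the Euclidean isoperimetric inequality up to the factor $\sqrt\pi/e>0.65$ in the ratio $|\partial\Sigma|^m/|\Sigma|^{m-1}$, in all dimensions $m\geq2$. The expected factor $1$ is not reached. The proof is based on repeatedly splitting a partition of unity at the barycenters of its pieces.
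\end{abstract}

\maketitle

\section{Introduction}

Let $M^n$ be a Cartan--Hadamard manifold, that is, a simply connected complete Riemannian manifold with sectional curvature at most zero. The Euclidean isoperimetric inequality is now known for domains in $M$, and for area-minimizing submanifolds. Its proofs deform the boundary until it has bounded mean curvature. This step is not available for a minimal submanifold which does not minimize area. We prove a sharp inequality which needs no curvature bound, and apply it to that problem.

Let $\Sigma^m$, $m\geq2$, be a smooth compact manifold, possibly with boundary, isometrically immersed in $M$. For a probability measure $\mu$ on $\Sigma$ and $t>0$, define the \emph{relaxed energy}
$$
W(t)\coloneqq\inf_T\int_\Sigma\Big(|dT|^2+t\dist^2\big(x,T(x)\big)\Big)\,d\mu,
$$
where $T$ ranges over smooth maps $\Sigma\to M$, and $|dT|$ is the Hilbert--Schmidt norm. The immersion itself shows that $W\leq m$, and constant maps show that $W(t)/t$ is bounded. So the integral over $t$ below is defined in $[-\infty,\infty)$.

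\begin{theorem}\label{thm:main}
Suppose that $\mu$ has a bounded density $f$ of bounded variation. Then
\begin{equation}\label{eq:main}
-\int_\Sigma f\log f\geq\frac m2\log(2\pi e)+\frac12\int_0^\infty\Big(W(t)-\frac{mt}{1+t}\Big)\frac{dt}{t}.
\end{equation}
The constant $2\pi e$ is optimal.
\end{theorem}

The left side equals $\log|\Sigma|$ when $f$ is constant. Thus a submanifold of small volume can be shortened substantially without moving its points far. Let $H$ be the mean curvature vector of $\Sigma$ (the trace of the second fundamental form), $\B^m$ be the Euclidean unit ball, and $\Sph^{m-1}\coloneqq\partial\B^m$.

\begin{theorem}\label{thm:iso}
With $\theta\coloneqq\sqrt\pi/e=0.652\ldots$,
\begin{equation}\label{eq:iso}
\frac{\big(|\partial\Sigma|+\int_\Sigma|H|\big)^m}{|\Sigma|^{m-1}}\geq\theta\,\frac{|\Sph^{m-1}|^m}{|\B^m|^{m-1}}.
\end{equation}
For surfaces, orientable or not, one may take $\theta=\frac12e^{11/24}=0.790\ldots$.
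\end{theorem}

Flat balls show that $\theta$ cannot exceed $1$. Hence \eqref{eq:iso} determines the best isoperimetric constant up to the factor $\theta^{1/m}\geq1-0.43/m$. It falls short of the expected value $\theta=1$, which we have not been able to prove.

For domains, the sharp inequality is the Cartan--Hadamard conjecture. Chen--Ghomi--Wang \cite{CGW,CGW2} established it for $5\leq n\leq9$, after earlier work in lower dimensions. It was then proved in all dimensions, and for integral fillings in CAT(0) spaces \cite{OAI1,OAI2}; see also \cite{ADNR,Lytchak}. Chen--Ma \cite{ChenMa} obtained the sharp logarithmic Sobolev inequality on submanifolds of $M$, which involves $\int f|H|^2$ and is due to Brendle \cite{BrendleLog} in $\R^n$. Theorem~\ref{thm:main} strengthens that inequality (Section~\ref{sec:sharp}).

For general submanifolds, inequalities of the form \eqref{eq:iso} go back to Allard \cite{Allard} and Michael--Simon \cite{MS} in $\R^n$, and to Hoffman--Spruck \cite{HS} in $M$, with factors $\theta$ which decay rapidly in $m$. In $\R^n$, the value $\theta=1$ was obtained by Brendle \cite{Brendle} in codimension at most two, and by Li--Wu--Zhou \cite{LWZ} for surfaces. In $M$, Choe \cite{Choe} obtained it for minimal surfaces with one or two boundary curves. See \cite{LWZ} for further references.

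We first describe the argument in $\R^n$ (Section~\ref{sec:euclidean}), where it rests on tools from estimation theory: the formula of Guo--Shamai--Verd\'u \cite{GSV}, the Cram\'er--Rao bound in the manner of van Trees \cite{vanTrees}, and Efroimovich's inequality \cite{Efroimovich}. In $M$, we replace Gaussian noise by a discrete form of Eldan's stochastic localization \cite{Eldan} (Section~\ref{sec:transition}). Each step uses normal coordinates at a barycenter, a device familiar from nonlinear spectral gaps \cite{IN}. Iterating this step gives \eqref{eq:main} (Section~\ref{sec:entropy}). To obtain \eqref{eq:iso}, we pass to a Cheeger subset of $\Sigma$ and estimate its relaxed energy by a calibration (Section~\ref{sec:iso}).

\section{The Euclidean Case}\label{sec:euclidean}

This section is motivation, and is not used in the proofs.

\subsection{Overview}
Let $x\in\Sigma\subset\R^n$ be a random point with law $\mu$. Observe $\sqrt t\,x+G$, where $G$ is an independent standard Gaussian vector, and let $a$ be the conditional mean of $x$. The mutual information $I(t)$ between $x$ and the observation satisfies $I'(t)=\frac12\mathbf E|x-a|^2$ \cite{GSV}. Put $T(x)\coloneqq\mathbf E(a\,|\,x)$. By the Cram\'er--Rao bound, the variance of $a$ given $x$ is at least $|dT|^2/t$. Hence
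$$
2I'(t)\geq\int_\Sigma\Big(|x-T|^2+\frac{|dT|^2}{t}\Big)d\mu\geq\frac{W(t)}{t}.
$$
For large $t$, $I(t)$ is close to $-\int f\log f+\frac m2\log(t/2\pi e)$, which leads to \eqref{eq:main}. For the standard Gaussian on $\R^m$ we have $W(t)=mt/(1+t)$, and the two sides of \eqref{eq:main} agree.

\subsection{The spectral form}
Let $f$ be constant, and expand the position vector as $x=\sum x_k\varphi_k$, where $\varphi_k$ are Neumann eigenfunctions of $\Sigma$, orthonormal in $L^2(\mu)$, with eigenvalues $\lambda_k$. The weights $w_k\coloneqq\lambda_k|x_k|^2/m$ add up to $1$, and $W(t)=m\sum w_kt/(t+\lambda_k)$. So \eqref{eq:main} reads
$$
|\Sigma|^{2/m}\prod_{\lambda_k>0}\lambda_k^{w_k}\geq2\pi e .
$$
When $\Sigma$ is closed, the arithmetic mean $\sum w_k\lambda_k$ equals $\int|H|^2d\mu/m$. Thus \eqref{eq:main} replaces the Willmore energy by a geometric mean, which is why it is useful in the presence of a boundary.

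\section{Transition to Cartan--Hadamard Manifolds}\label{sec:transition}

Regard $\Sigma$ as a domain in a closed $m$-manifold $\hS$. Since $M$ is contractible, the immersion extends to a smooth map $\iota\colon\hS\to M$. Choose a metric $g$ on $\hS$ which dominates the pullback metric and equals it near $\Sigma$. We write $x$ for $\iota(x)$, extend $f$ by zero, and let $R$ be the diameter of a closed geodesic ball containing $\iota(\hS)$. Integrals without an indicated measure are taken with respect to the volume of $\hS$.

\subsection{Barycenters}
We use two standard comparison facts. The map $\log_a\coloneqq\exp_a^{-1}\colon M\to T_aM$ is $1$-Lipschitz. The function $\frac12\dist^2(\cdot,a)$ is smooth, has gradient $-\log_ya$ at $y$, and has Hessian at least the identity.

Consequently, for a finite nonzero measure $\nu$ of compact support, $\int\dist^2(\cdot,y)\,d\nu(y)$ has a unique minimum point $a$, the \emph{barycenter} of $\nu$ \cite{Karcher,Sturm}. It lies in every closed ball containing the support, and for all $z\in M$,
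\begin{equation}\label{eq:bar}
\int\log_ay\,d\nu=0,\qquad
\int\dist^2(z,y)\,d\nu\geq\int\big(\dist^2(z,a)+\dist^2(a,y)\big)\,d\nu .
\end{equation}

\subsection{Partitions}
A \emph{partition} is a finite family $\p=(p_j)$ of smooth positive functions on $\hS$ with $\sum p_j=1$. Let $c_j\coloneqq\int p_j\,d\mu$, and $a_j\in M$ be the barycenter of the image of $p_j\mu$. Define the \emph{Fisher form}, \emph{information}, and \emph{error} of $\p$ by
\begin{gather*}
F(\p)\coloneqq\sum_j\frac{dp_j\otimes dp_j}{p_j},\qquad
I(\p)\coloneqq\sum_j\int p_j\log\frac{p_j}{c_j}\,d\mu,\\
D(\p)\coloneqq\sum_j\int p_j\dist^2(x,a_j)\,d\mu .
\end{gather*}
The next lemma replaces the formula for $I'(t)$.

\begin{lemma}\label{lem:split}
For every partition $\p$ and $\delta>0$, there is a partition $\p'$ with
$$
F(\p')\leq F(\p)+\delta g,\qquad
I(\p')\geq I(\p)+\frac{\delta\,D(\p)}{2(1+nR^2\delta)} .
$$
\end{lemma}

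\begin{proof}
Let $\ell_{j1},\dots,\ell_{jn}$ be the coordinates of $\log_{a_j}x$ in an orthonormal basis. By \eqref{eq:bar} and the Lipschitz bound,
$$
\int\ell_{ji}\,p_j\,d\mu=0,\qquad
\sum_i\ell_{ji}^2=\dist^2(x,a_j)\leq R^2,\qquad
\sum_id\ell_{ji}\otimes d\ell_{ji}\leq g .
$$
Define $\eps>0$ by $\eps^2=n\delta/(1+nR^2\delta)$, so that $\eps R<1$. Let $\p'$ consist of the functions $p_j(1\pm\eps\ell_{ji})/(2n)$, for all $j$, $i$, and both signs. For each $j$, the factors multiplying $p_j$ add up to $1$. So the mixed terms in $F(\p')$ cancel, and
$$
F(\p')-F(\p)=\sum_{j,i}p_j\,\frac{\eps^2\,d\ell_{ji}\otimes d\ell_{ji}}{n(1-\eps^2\ell_{ji}^2)}
\leq\frac{\eps^2}{n(1-\eps^2R^2)}\,g=\delta g .
$$
Each new function has $\mu$-integral $c_j/(2n)$. Since $\sum_\pm(1\pm s)\log(1\pm s)\geq s^2$ for $|s|<1$,
$$
I(\p')-I(\p)=\frac1{2n}\sum_{j,i,\pm}\int p_j(1\pm\eps\ell_{ji})\log(1\pm\eps\ell_{ji})\,d\mu\geq\frac{\eps^2}{2n}D(\p),
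$$
which is the second inequality.
\end{proof}

Averaging the points $a_j$ gives the analogue of the Cram\'er--Rao bound.

\begin{lemma}\label{lem:average}
If $F(\p)\leq tg$, where $t>0$, then $D(\p)\geq W(t)/t$.
\end{lemma}

\begin{proof}
Let $T(x)$ be the barycenter of the points $a_j$ with weights $p_j(x)$, and set $v\coloneqq\sum p_j\dist^2(T,a_j)$. By \eqref{eq:bar},
$$
\sum_jp_j(x)\dist^2(x,a_j)\geq\dist^2\big(x,T(x)\big)+v(x).
$$
So it suffices to show that $T$ is smooth and $|dT|^2\leq tv$.

The point $T(x)$ solves $\sum p_j\log_Ta_j=0$. Let $\mathcal H$ be the Hessian of $\frac12\sum p_j(x)\dist^2(\cdot,a_j)$ at $T(x)$, which is at least the identity. By the implicit function theorem $T$ is smooth, and
$$
\mathcal H\,dT(w)=\sum_jdp_j(w)\log_Ta_j .
$$
For $\eta\in T_{T(x)}M$ and $|w|=1$, the Cauchy--Schwarz inequality gives
$$
\langle\mathcal H\,dT(w),\eta\rangle^2\leq t\sum_jp_j\langle\log_Ta_j,\eta\rangle^2 .
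$$
Maximize over $w$, and then sum over an orthonormal basis of vectors $\eta$. This yields $|dT|^2\leq|\mathcal H\,dT|^2\leq tv$.
\end{proof}

\subsection{The displacement field}
For a vector field $X$ of $M$ along $\Sigma$, let $\dv X\coloneqq\sum\langle\nabla_{e_i}X,e_i\rangle$, where $e_i$ is an orthonormal basis of $T_x\Sigma$. Similarly, for a linear map $S\colon T_x\Sigma\to T_xM$, let $\tr S\coloneqq\sum\langle Se_i,e_i\rangle$.

\begin{lemma}\label{lem:disp}
For a smooth map $T\colon\Sigma\to M$, set
$$
Y\coloneqq-\log_xT(x),\qquad r\coloneqq|Y|,\qquad Sw\coloneqq w-d(\log_x)\big(dT(w)\big).
$$
Then $m-|dT|^2\leq2\tr S-|S|^2$ and $\dv Y\geq\tr S$. Where $r>0$, we have $\nabla r=S^*N$, with $N\coloneqq Y/r$.
\end{lemma}

\begin{proof}
Since $\log_x$ is $1$-Lipschitz, $|dT|^2\geq\sum|e_i-Se_i|^2$, which is the first inequality. Differentiating $Y$ in its two arguments gives $\nabla_wY=Sw+\mathcal Ew$, where $\mathcal E$ is the Hessian of $\frac12\dist^2(\cdot,T(x))$ at $x$ minus the identity. The operator $\mathcal E$ is symmetric and nonnegative, and annihilates the radial vector $N$. The other two claims follow.
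\end{proof}

\section{Proof of the Entropy Inequality}\label{sec:entropy}

\subsection{An upper bound for information}
We need two known inequalities on the closed manifold $\hS$. For smooth $\rho>0$ with $\int\rho=1$,
\begin{align}
\int\rho\log\rho&\leq\frac m2\log\Big(\frac1{2\pi em}\int\frac{|\nabla\rho|^2}{\rho}+C\Big),\label{eq:lsi}\\
\int\rho^{1+2/m}&\leq C\Big(\int\frac{|\nabla\rho|^2}{\rho}+1\Big).\label{eq:moser}
\end{align}
Here and in the next proof, $C$ denotes constants depending only on $\hS$ and $f$. The second inequality is the usual Gagliardo--Nirenberg inequality for $\sqrt\rho$. The first is the scale-optimized form of the main theorem of \cite{BrendleLog}, applied to any isometric embedding of $\hS$ in a Euclidean space. The mean curvature of that embedding affects only $C$.

\begin{lemma}\label{lem:upper}
As $\tau\to\infty$, uniformly over partitions with $F(\p)\leq\tau g$,
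$$
I(\p)\leq-\int f\log f+\frac m2\log\frac{\tau}{2\pi e}+o(1).
$$
\end{lemma}

\begin{proof}
Let $s\coloneqq\tau^{-1/4}<1$ and $f_s\coloneqq(1-s)e^{s^2\Delta}f+s/|\hS|$. Since $f$ is bounded and has bounded variation, $f_s$ is a smooth probability density with
$$
s/C\leq f_s\leq C,\qquad|\nabla f_s|\leq C/s,\qquad\int|f-f_s|\leq Cs .
$$
Put $b_j\coloneqq\int p_jf_s$ and $K\coloneqq\sum p_j\log(p_j/b_j)\geq0$. As $\sum c_j\log(c_j/b_j)\geq0$,
\begin{equation}\label{eq:two}
I(\p)\leq\int Kf\leq\int Kf_s+\int K|f-f_s| .
\end{equation}

For the first term, let $\rho_j\coloneqq p_jf_s/b_j$. Since $\sum dp_j=0$,
$$
\sum_jb_j\int\frac{|\nabla\rho_j|^2}{\rho_j}=\int f_s\tr F(\p)+\int\frac{|\nabla f_s|^2}{f_s}\leq m\tau+C\tau^{3/4}.
$$
So \eqref{eq:lsi} and the concavity of the logarithm give
$$
\int Kf_s=\sum_jb_j\int\rho_j\log\rho_j-\int f_s\log f_s
\leq\frac m2\log\frac\tau{2\pi e}-\int f\log f+o(1).
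$$

For the second term, Jensen's inequality gives $e^{2K/m}\leq\sum p_j^{1+2/m}b_j^{-2/m}$. Apply \eqref{eq:moser} to $p_j/\int p_j$, and use $\int p_j\leq Cb_j/s$. Then
$$
\int e^{2K/m}\leq Cs^{-2/m}\int\big(\tr F(\p)+1\big)\leq C\tau^2 .
$$
Since $K\leq2m\log\tau+\frac m2\tau^{-4}e^{2K/m}$, the last term in \eqref{eq:two} is at most $Cs\log\tau+C\tau^{-2}$, which tends to zero.
\end{proof}

\subsection{The entropy inequality}
Fix $\tau>0$ and an integer $k\geq2$, and let $\delta\coloneqq\tau/k$. Starting from the trivial partition, apply Lemma~\ref{lem:split} repeatedly. We obtain partitions $\p_1,\dots,\p_k$ with $F(\p_i)\leq i\delta g$. The function $W(t)/t$ is nonincreasing, by its definition. So Lemma~\ref{lem:average} gives
$$
2(1+nR^2\delta)\,I(\p_k)\geq\delta\sum_{i=1}^{k-1}\frac{W(i\delta)}{i\delta}\geq\int_\delta^\tau\frac{W(t)}t\,dt .
$$
Apply Lemma~\ref{lem:upper} to $\p_k$, and let $k\to\infty$. Then
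$$
\frac12\int_0^\tau\frac{W(t)}t\,dt\leq-\int f\log f+\frac m2\log\frac\tau{2\pi e}+o(1).
$$
Subtracting $\frac m2\log(1+\tau)=\frac12\int_0^\tau m\,dt/(1+t)$ and letting $\tau\to\infty$ proves \eqref{eq:main}.

\subsection{Sharpness}\label{sec:sharp}
Let $f=u^2$, where $u$ is smooth and vanishes near $\partial\Sigma$, and set $J\coloneqq\int_\Sigma(4|\nabla u|^2+|H|^2u^2)$. For any $T$ and any constant $\kappa\geq0$, Lemma~\ref{lem:disp} and $|S|^2\geq(\tr S)^2/m$ give
$$
m-|dT|^2\leq m(1-\kappa)^2+2\kappa\dv Y .
$$
Since $H$ is normal to $\Sigma$, the divergence theorem yields
$$
2\kappa\int\dv Y\,d\mu=-2\kappa\int_\Sigma\langle uY,2\nabla u+uH\rangle\leq t\int r^2d\mu+\frac{\kappa^2J}t .
$$
Minimizing over $\kappa$, we find $m-W(t)\leq mJ/(J+mt)$. Hence \eqref{eq:main} implies
$$
\int_\Sigma f\log f\leq\frac m2\log\frac{J}{2\pi em},
$$
the logarithmic Sobolev inequality of \cite{BrendleLog,ChenMa}. Its constant is optimal for domains in $\R^m$, as truncated Gaussians show. So the constant in \eqref{eq:main} is optimal too, and Theorem~\ref{thm:main} is proved.

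\section{Proof of the Isoperimetric Inequality}\label{sec:iso}

\subsection{Reduction to a Cheeger set}
For a set $E\subset\Sigma$ of finite perimeter, let $P(E)$ be its perimeter in $\hS$ plus $\int_E|H|$. Set
$$
h\coloneqq\inf_{E\subset\Sigma,\ |E|>0}\frac{P(E)}{|E|}.
$$
The quotient tends to infinity as $|E|\to0$, by the isoperimetric inequality in $\hS$. So compactness and lower semicontinuity \cite{Maggi} provide a minimizer $\Omega$. From now on, let
$$
d\mu\coloneqq\frac{\1_\Omega}{|\Omega|}\,d\mathrm{vol},\qquad
\sigma\coloneqq\frac{|D\1_\Omega|}{|\Omega|}+|H|\,\mu ,
$$
where $|D\1_\Omega|$ is the perimeter measure. The total mass of $\sigma$ is $h$. By the divergence theorem, every Lipschitz vector field $X$ of $M$ along $\Sigma$ satisfies
\begin{equation}\label{eq:first}
\int\dv X\,d\mu\leq\int|X|\,d\sigma .
\end{equation}
Taking for $X$ the gradient of a squared distance function shows that $h>0$. We rescale so that $h=m$. Then $P(\Sigma)\geq m|\Sigma|$, and the left side of \eqref{eq:iso} is at least $m^m|\Omega|$. Thus it suffices to prove
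\begin{equation}\label{eq:goal}
|\Omega|\geq\theta|\B^m| .
\end{equation}

The minimality of $\Omega$ enters through the inequality
\begin{equation}\label{eq:trace}
\int\varphi\,d\sigma\leq\int\big(m\varphi+|\nabla\varphi|\big)\,d\mu,
\end{equation}
valid for all Lipschitz functions $\varphi$ on $\Sigma$. To see this, note that by the coarea formula $|Du|(\hS)+\int_\Sigma|H|u\geq m\int u$ for every $u\geq0$ of bounded variation which vanishes off $\Sigma$. With $c\coloneqq\max\varphi$ and $u=(c-\varphi)\1_\Omega$, this gives
$$
\int(c-\varphi)\,d\sigma+\int|\nabla\varphi|\,d\mu\geq m\int(c-\varphi)\,d\mu,
$$
and the terms containing $c$ cancel.

\subsection{The general estimate}
We now test \eqref{eq:first} and \eqref{eq:trace} with functions of the displacement.

\begin{proposition}\label{prop:cal}
Let $\kappa\colon[0,\infty)\to[0,1]$ be nonincreasing and $\gamma\colon[0,\infty)\to\R$ be nondecreasing, both Lipschitz and piecewise smooth. Suppose that $\psi(r)\coloneqq r\kappa(r)-\gamma(r)$ is $C^1$ and $\psi\leq\bar\psi$, for a constant $\bar\psi$. Then $m-W(t)\leq\sup_{r\geq0}G(r)$, where
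\begin{equation}\label{eq:G}
G\coloneqq(m-1)(1-\kappa)^2+(1-\psi')^2+2m(\bar\psi-\psi+r\kappa)-tr^2 .
\end{equation}
\end{proposition}

\begin{proof}
Fix a smooth map $T$, use the notation of Lemma~\ref{lem:disp}, and let $X\coloneqq\kappa(r)Y$. We claim that, almost everywhere,
\begin{equation}\label{eq:point}
m-|dT|^2-2\dv X+2\big|\nabla\gamma(r)\big|\leq(m-1)(1-\kappa)^2+(1-\psi')^2 .
\end{equation}
Almost everywhere on $\{r=0\}$ we have $dT=d\iota$, $\nabla X=0$, and $\nabla r=0$, so the left side vanishes. Suppose then that $r>0$. At the break points of $\kappa$ and $\gamma$ we may use right derivatives, since $\nabla r=0$ almost everywhere on a level set.

Put $A\coloneqq\gamma'-r\kappa'\geq0$. By Lemma~\ref{lem:disp}, $\dv X\geq\kappa\tr S+r\kappa'|\nabla r|$. So the left side of \eqref{eq:point} is at most
$$
2(1-\kappa)\tr S-|S|^2+2A|\nabla r| .
$$
Write $Sw=\langle\nabla r,w\rangle N+S'w$, where $S'$ takes values in $N^\perp$. Let $\alpha\leq1$ be the length of the component of $N$ tangent to $\Sigma$. The projection of $T_x\Sigma$ to $N^\perp$ has squared Hilbert--Schmidt norm $m-\alpha^2$. Therefore
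$$
|S|^2=|\nabla r|^2+|S'|^2,\qquad\tr S\leq\alpha|\nabla r|+\sqrt{m-\alpha^2}\,|S'| .
$$
Maximizing over $|\nabla r|$ and $|S'|$ gives the bound
$$
(m-\alpha^2)(1-\kappa)^2+\big(\alpha(1-\kappa)+A\big)^2
\leq(m-1)(1-\kappa)^2+(1-\kappa+A)^2 .
$$
Since $1-\kappa+A=1-\psi'$, this proves \eqref{eq:point}.

Next, $|X|=\psi(r)+\gamma(r)$. So \eqref{eq:first} and \eqref{eq:trace} yield
$$
\int\dv X\,d\mu\leq m\bar\psi+\int\big(m\gamma(r)+|\nabla\gamma(r)|\big)\,d\mu .
$$
Adding twice this inequality to the integral of \eqref{eq:point}, we obtain
$$
m-\int\big(|dT|^2+tr^2\big)\,d\mu\leq\int G(r)\,d\mu .
$$
Since $T$ was arbitrary, the proposition follows.
\end{proof}

\subsection{Calibration}
Fix $t>0$. Define $b>0$ by $b^2+mb=t$, and set
$$
\beta\coloneqq\frac b{b+m},\qquad
\lambda\coloneqq\frac{m^2}{m^2+(m-1)t},\qquad
\kappa_0\coloneqq1-\lambda,\qquad
r_1\coloneqq\frac{b+m\kappa_0}{t}.
$$
Choose $\psi$, $\kappa$, and $\gamma$ by
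$$
\psi(0)=0,\qquad\psi'=b\,(r_1-r)_+,\qquad
\kappa=\max\{\kappa_0,\psi/r\},\qquad\gamma=(\kappa_0r-\psi)_+,
$$
and let $\bar\psi\coloneqq\psi(r_1)$. Since $\psi$ is concave, $\kappa$ is nonincreasing and $\gamma$ is nondecreasing. Moreover $\kappa(0)=br_1=\kappa_0+\beta\lambda\leq1$. So Proposition~\ref{prop:cal} applies.

Let $G_0$ be the expression \eqref{eq:G} with $\kappa_0$ in place of $\kappa$. For $r\leq r_1$ we have $\bar\psi-\psi=b(r_1-r)^2/2$, and
$$
G_0=(m-1)\lambda^2+1-2b(r_1-r)+t(r_1-r)^2+2m\kappa_0r-tr^2 .
$$
The quadratic terms in $r$ cancel, and the linear ones cancel by the choice of $r_1$. Thus $G_0$ is constant on $[0,r_1]$, with value
\begin{equation}\label{eq:Q}
Q(t)\coloneqq(m-1)\lambda^2+1+\frac{m^2\kappa_0^2-b^2}{t}=(m-1)\lambda+\frac m{b+m}.
\end{equation}
For $r>r_1$ we have $G_0'=2m\kappa_0-2tr<0$. Hence $G_0\leq Q$ everywhere.

It remains to compare $G$ with $G_0$. Let $r_0\coloneqq2\lambda/(b+m)$. Since $m\kappa_0=\lambda(m-1)t/m\geq\lambda b$, we have $r_0\leq r_1$. It follows that $\kappa=\kappa_0$, and so $G=G_0$, for $r\geq r_0$. For $r=(1-u)r_0$, with $0\leq u\leq1$, we have $\kappa=\kappa_0+\beta\lambda u$, and
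$$
G-G_0=\beta\lambda^2u\Big(4(1-\beta)(1-u)-(m-1)(2-\beta u)\Big).
$$
If $m\geq3$, the last factor is nonpositive. If $m=2$, it equals $2-4\beta-(4-5\beta)u$, which is nonpositive when $\beta\geq1/2$. Maximizing over $u$ in the remaining case, we conclude that
\begin{equation}\label{eq:W}
m-W(t)\leq Q(t)+Z(t),
\end{equation}
where $Z\coloneqq\beta(1-2\beta)^2/(4-5\beta)$ if $m=2$ and $\beta<1/2$, and $Z\coloneqq0$ otherwise.

\subsection{Integration}

\begin{proof}[Proof of Theorem~\ref{thm:iso}]
Theorem~\ref{thm:main} applies to $f=\1_\Omega/|\Omega|$. With \eqref{eq:W}, it gives
$$
\log|\Omega|\geq\frac m2\log(2\pi e)-\frac12\int_0^\infty\Big(Q+Z-\frac m{1+t}\Big)\frac{dt}t .
$$
Using $dt/t=db/b+db/(b+m)$ for the second integral below, we find
$$
\int_0^\infty\Big(\lambda-\frac1{1+t}\Big)\frac{dt}t=\log\frac{m^2}{m-1},\qquad
\int_0^\infty\Big(\frac m{b+m}-\frac1{1+t}\Big)\frac{dt}t=2\log m+1 .
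$$
So, by \eqref{eq:Q},
\begin{equation}\label{eq:vol}
|\Omega|\geq\Big(\frac{2\pi e}m\Big)^{m/2}\frac{1}{\sqrt{em}}\Big(1-\frac1m\Big)^{(m-1)/2}
\exp\Big(-\frac12\int_0^\infty Z\,\frac{dt}t\Big).
\end{equation}

Suppose that $m\geq3$, so that $Z=0$. Stirling's inequality gives $|\B^m|\leq(2\pi e/m)^{m/2}/\sqrt{\pi m}$, and $(1-1/m)^{m-1}\geq1/e$. Thus \eqref{eq:goal} holds with $\theta=\sqrt\pi/e$.

Suppose that $m=2$. Then $dt/t=(1+\beta)\,d\beta/\big(\beta(1-\beta)\big)$. Furthermore $3(1-2\beta)(1+\beta)\leq(1-\beta)(4-5\beta)$, since the difference is $11\beta^2-6\beta+1>0$. Hence
$$
\int_0^\infty Z\,\frac{dt}t\leq\frac13\int_0^{1/2}(1-2\beta)\,d\beta=\frac1{12}.
$$
Now \eqref{eq:vol} gives $|\Omega|\geq\frac\pi2e^{11/24}$, which is \eqref{eq:goal} with $\theta=\frac12e^{11/24}$.
\end{proof}

\begin{note}
The proof applies to any set $E\subset\Sigma$ of finite perimeter, by minimizing over subsets of $E$. It gives $P(E)\geq m(\theta|\B^m|)^{1/m}|E|^{(m-1)/m}$. The coarea formula then yields the Michael--Simon inequality
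$$
\int_\Sigma\big(|\nabla u|+|H|u\big)+\int_{\partial\Sigma}u\geq m\big(\theta|\B^m|\big)^{1/m}\Big(\int_\Sigma u^{m/(m-1)}\Big)^{(m-1)/m}
$$
for smooth functions $u\geq0$ on $\Sigma$.
\end{note}

\end{document}
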